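\documentclass[11pt,oneside,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[totalwidth=14cm,totalheight=20.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CH}{\mathbb{CH}^2_\tau}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\rel}{\operatorname{rel}}
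\newcommand{\odd}{\mathrm{odd}}
\newcommand{\F}{\mathsf F}
\newcommand{\n}{\mathsf n}
\newcommand{\I}{\mathcal I}
\newcommand{\B}{\mathcal B}
\newcommand{\topic}[1]{\medskip\noindent\underline{\emph{#1}}\par\nobreak\smallskip\noindent}

\title[Minimal surfaces with prescribed holonomy in $\SL(3,\C)$]{Complex Lagrangian minimal surfaces with prescribed holonomy in $\SL(3,\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove a global existence theorem for complex Lagrangian minimal surfaces in the bi-complex hyperbolic plane. For a closed surface of genus at least three, every quasi-Hitchin representation in $\SL(3,\C)$ is the holonomy of infinitely many such surfaces with positive first fundamental form. The same is true of every irreducible Borel Anosov representation, and of all representations in an open dense set of full measure. This is an analogue in rank two of the theorem of Gallo, Kapovich and Marden on complex projective structures. We solve the structure equations around a large quadratic differential, and we compute the holonomy of the solutions by abelianization along a pseudo-Anosov foliation.
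\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\noindent Let $S$ be a closed oriented surface of genus $g$. Every Hitchin representation of $\pi_1(S)$ in $\SL(3,\R)$ preserves a unique hyperbolic affine sphere, and this fact identifies the Hitchin component with a bundle of cubic differentials (\cite{Lof01},\cite{Lab07}). Rungi and Tamburelli (\cite{RT24}) found a complex counterpart of affine spheres, the \emph{complex Lagrangian minimal surfaces} in the bi-complex hyperbolic plane $\CH$. They used them to parameterize a neighborhood of the Fuchsian locus in the $\SL(3,\C)$-character variety, and they proposed them as the right tool for the whole quasi-Hitchin space. The first thing that such a program needs is existence: does a given representation preserve one of these surfaces? Their structure equations have complex coefficients, so that neither the maximum principle nor minimization of energy is available. The purpose of this paper is to answer the question for all quasi-Hitchin representations, and for almost all representations, when $g\ge3$.

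\topic{Quasi-Hitchin representations}
A representation is \emph{quasi-Hitchin} if it can be joined to a Hitchin representation through Borel Anosov representations in $\SL(3,\C)$. A complex Lagrangian minimal surface is \emph{positive} if its first fundamental form is a positive complex metric (Section \ref{sec:surfaces}). Positivity makes the structure equations elliptic. It also attaches to the surface two complex structures $J_1,J_2$ on $S$ and two holomorphic cubic differentials.

\begin{mainthm}\label{thm:A}
Let $g\ge3$, and let $\rho:\pi_1(S)\to\SL(3,\C)$ be quasi-Hitchin, or irreducible and Borel Anosov. Then there are infinitely many $\rho$-equivariant positive complex Lagrangian minimal immersions $\widetilde S\to\CH$. Their complex structures $J_1$ form an unbounded subset of Teichm\"uller space.
\end{mainthm}

\noindent Thus existence holds on the entire quasi-Hitchin space. Uniqueness, on the other hand, is a local phenomenon only: globally it fails for every quasi-Hitchin representation, including the Fuchsian ones.

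\topic{Beyond Anosov representations}
One might expect the existence of a positive surface to force some discreteness on the holonomy. This is far from true.

\begin{mainthm}\label{thm:B}
Let $g\ge3$. The conclusion of Theorem \ref{thm:A} holds for all $\rho$ in an open dense subset of full measure of $\Hom(\pi_1(S),\SL(3,\C))$.
\end{mainthm}

\noindent By \cite[\S3.3]{RT24}, a positive surface determines a bi-complex Higgs bundle together with a solution of its Hitchin equation. So Theorems \ref{thm:A} and \ref{thm:B} are also existence theorems of Corlette--Donaldson type for these bundles, with the complex structures allowed to vary.

Both results come from one explicit criterion. Call a matrix \emph{loxodromic} if its eigenvalues have distinct moduli. Let $\gamma$ be a non-separating simple closed curve with $\rho(\gamma)$ loxodromic. Each lift of a puncture of $S\setminus\gamma$ is stabilized by a conjugate of $\gamma^{\pm1}$, which we orient as a boundary curve, and so it carries an attracting flag. We say that $\rho$ is \emph{admissible} if, for some such $\gamma$, the surface $S\setminus\gamma$ has an ideal triangulation such that each puncture is joined to itself by an edge, and the three flags of each triangle are in general position (Section \ref{sec:flags}).

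\begin{mainthm}\label{thm:C}
Let $g\ge3$. The conclusion of Theorem \ref{thm:A} holds for every admissible representation.
\end{mainthm}

\topic{The method}
We are free to precompose $\rho$ with a mapping class. We use a high power of a pseudo-Anosov element of the Torelli group. The resulting representation is close to an abelian one along the horizontal foliation of a large quadratic differential $R^2q$. Its abelian periods split into a part of size $R$, which belongs to $\SL(2,\C)$, and a remaining part of size at most $(\log R)^2$.

We then construct a $(16g-16)$-dimensional family of solutions of the structure equations with the same behavior. The large periods come from a complex projective structure, and the others from the two cubic differentials. The equations can be solved as long as the product of the cubic differentials is small. Therefore one of them must nearly vanish at the zeros of $q$. This restriction leaves an error of order $\log R$ in $4g-5$ of the periods, and removing it is the main difficulty. Periods matter only modulo $2\pi i$, so we may add large imaginary multiples to them at no cost. When $J_1\ne J_2$ these multiples have a real effect on the defective periods, and for $g\ge3$ they cancel the error.

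\topic{Comparison with other work}
The existence results in \cite{RT24} hold near the Hitchin locus and near certain representations in $\mathrm{SU}(2,1)$. El Emam and Sagman (\cite{ES24},\cite{ES25}) introduced the closely related complex affine spheres and complex harmonic maps. They obtained solutions near the Hitchin locus and near the loci where one cubic differential vanishes, whose holonomies are those of opers. These works prescribe the holomorphic data. To our knowledge, no earlier result produces a surface for an arbitrary quasi-Hitchin representation.

The model for our statements is the theorem of Gallo, Kapovich and Marden (\cite{GKM00}) that every non-elementary representation in $\SL(2,\C)$ is the holonomy of a complex projective structure. Positive complex metrics were related to projective structures by Bonsante and El Emam (\cite{BEE22}). Our background structures play the role of the highly grafted structures studied by Baba (\cite{Bab15}). The invariants of Section \ref{sec:abel} are not new. They are a version for foliations of the coordinates of Bonahon (\cite{Bon96}), Fock--Goncharov (\cite{FG06}), Bonahon--Dreyer (\cite{BD17}) and Maloni--Martone--Mazzoli--Zhang (\cite{MMMZ23}), written in the language of abelianization (\cite{GMN13},\cite{Fen15}; see also \cite{BF24}). We give proofs because we need estimates.

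Our argument does not cover genus two (Remark \ref{rmk:two}). We also do not claim that our surfaces are embedded, or that they can be deformed to affine spheres.

\subsection*{Outline of the paper}
Section \ref{sec:back} contains the form of the structure equations that we use, and some facts on flags and pseudo-Anosov maps. In Section \ref{sec:abel} we define the abelian invariant of a flat bundle and follow it under iteration. Section \ref{sec:periods} proves the transversality statement that removes the logarithmic error. Section \ref{sec:solutions} is the analytic part: there we construct the solutions and estimate their invariants. Theorem \ref{thm:C} is proved in Section \ref{sec:proofC}, Theorem \ref{thm:A} in Section \ref{sec:proofA} and Theorem \ref{thm:B} in Section \ref{sec:proofB}.

\section{Background material}\label{sec:back}
\noindent In this section we fix notation and reduce the construction of minimal surfaces to a problem about connections. The letters $C$ and $\delta$ denote positive constants whose values may change.

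\subsection{Minimal surfaces and flat connections}\label{sec:surfaces}
We use the incidence model of \cite[\S2.3]{RT24}:
\[
\CH=\{(u,\varphi)\in\C^3\times(\C^3)^*\ |\ \varphi(u)=-1\}/\C^*,\qquad \lambda\cdot(u,\varphi)=(\lambda u,\lambda^{-1}\varphi).
\]
Tangent vectors are pairs $(\dot u,\dot\varphi)$ with $\varphi(\dot u)=\dot\varphi(u)=0$. Up to constant factors, the holomorphic metric and the symplectic form are the symmetric and the skew part of the pairing $\dot\varphi'(\dot u)$. The para-complex structure is $\mathbf P(\dot u,\dot\varphi)=(\dot u,-\dot\varphi)$. An immersed surface whose induced metric $h$ is non-degenerate on $\C T\widetilde S$ is \emph{complex Lagrangian} if the symplectic form vanishes on it, and \emph{minimal} if its second fundamental form $\mathrm{II}$ is traceless. It is \emph{positive} if the two isotropic lines of $h$ lie in different components of $\mathbb P(\C T\widetilde S)\setminus\mathbb P(T\widetilde S)$.

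Let $V\to S$ be a complex vector bundle of rank three with a non-degenerate symmetric form $\langle\cdot,\cdot\rangle$ and a compatible volume form. Let $A$ be an orthogonal connection and $f$ a field of isotropic lines. For $v\in f$ we write $v^2=\langle v,\cdot\rangle v$. These endomorphisms span a line bundle $N_f\subset\mathfrak{sl}(V)$. If $v$ spans $f$ and $m$ spans a complement of $f$ in $f^\perp$, then $Av=\vartheta v+\varepsilon m$ for two $1$-forms $\vartheta,\varepsilon$. We call $f$ \emph{positive} or \emph{negative} if $\varepsilon:TS\to\C$ is an isomorphism that preserves or reverses the orientation. For $\Psi=\psi\,v^2\in\Omega^1(N_f)$, differentiation gives
\begin{equation}\label{eq:codazzi}
d_A\Psi=0\quad\Longleftrightarrow\quad d\psi+2\vartheta\wedge\psi=0\ \text{ and }\ \varepsilon\wedge\psi=0 .
\end{equation}

\begin{prop}\label{prop:frame}
Let $f_1$ be positive, let $f_2$ be negative, and assume $f_1\neq f_2$ at every point. Suppose that $\Psi_j\in\Omega^1(N_{f_j})$ satisfy
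\begin{equation}\label{eq:system}
d_A\Psi_1=d_A\Psi_2=0,\qquad F_A+[\Psi_1\wedge\Psi_2]=0 .
\end{equation}
Then $\nabla=A+\Psi_1+\Psi_2$ is flat, and its holonomy is that of an equivariant positive complex Lagrangian minimal immersion. The complex structure $J_1$ is the one defined by the form $\varepsilon$ of $f_1$.
\end{prop}
\begin{proof}
Put $\Psi=\Psi_1+\Psi_2$. Flatness follows from $\Psi_j\wedge\Psi_j=0$. The volume form selects a section $n\perp f_1\oplus f_2$ with $\langle n,n\rangle=-1$. Choose locally $v_j\in f_j$ with $\langle v_1,v_2\rangle=1$. Then $\Psi n=0$ and $An=\varepsilon_2v_1+\varepsilon_1v_2$, where $\varepsilon_j$ is the form of $f_j$.

Trivialize $V$ on $\widetilde S$ by $\nabla$, and let $F=n$ and $F^*=\langle n,\cdot\rangle$. The dual of $\nabla$ is $A-\Psi$. Hence $F^*(F)=-1$, $F^*(dF)=dF^*(F)=0$, and
\[
dF^*(Y)\big(dF(X)\big)=\langle A_Xn,A_Yn\rangle .
\]
This is symmetric, so $(F,F^*)$ is an equivariant complex Lagrangian immersion with positive metric $h=2\varepsilon_1\varepsilon_2$. Up to a constant, the product of $\mathrm{II}(X,Y)$ with $\mathbf PZ$ is
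\[
dF^*(Z)(F_{XY})-F^*_{XY}\big(dF(Z)\big)=2\langle\Psi(X)A_Yn,A_Zn\rangle .
\]
If $\Psi_j=\psi_jv_j^2$, the right side is $2(\psi_1\varepsilon_1^2+\psi_2\varepsilon_2^2)$. By \eqref{eq:codazzi}, $\psi_j$ is a multiple of $\varepsilon_j$, so this tensor is traceless.
\end{proof}

\noindent The map $F$ in this proof is a complex affine sphere in the sense of \cite{ES24}.

\subsection{Triples of flags}\label{sec:flags}
A flag $\F=(u,\varphi)$ consists of a vector and a covector, each up to scale, with $\varphi(u)=0$. Three pairwise transverse flags $\F_j=(u_j,\varphi_j)$ have the triple ratio
\[
t=\frac{\varphi_1(u_2)\varphi_2(u_3)\varphi_3(u_1)}{\varphi_1(u_3)\varphi_2(u_1)\varphi_3(u_2)}\in\C^* .
\]
They are \emph{in general position} if $t\ne-1$. One has $t=-1$ exactly when the three points are collinear or the three lines are concurrent. The unipotent group that fixes a flag acts simply transitively on the flags transverse to it. So there are three canonical unipotent moves
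\[
(\F_1,\F_2)\to(\F_1,\F_3)\to(\F_2,\F_3)\to(\F_2,\F_1).
\]
Let $W$ be their composition. Put $L_1=\C u_1$, $L_2=\ker\varphi_1\cap\ker\varphi_2$ and $L_3=\C u_2$, and write $u_3=v_1+v_2+v_3$ with $v_j\in L_j$.

\begin{lemma}\label{lm:flags}
We have $Wv_3=v_1$ and $Wv_1=tv_3$. If $t\ne-1$, we can scale $u_3$ so that $\det(v_1,v_2,v_3)=1$, and then $\F_3$ is determined by the lines $L_j$, by $W$ and by $v_1$.
\end{lemma}
\begin{proof}
By transversality we may take $u_1=v_1$ and $u_2=v_3$. Then $t=\varphi_3(v_1)/\varphi_3(v_3)$. Each move preserves the vector and the covector of the flag that it fixes. So the moves send $v_3\mapsto u_3\mapsto u_3\mapsto v_1$ and $v_1\mapsto v_1\mapsto tv_3\mapsto tv_3$. Finally $\varphi_3(v_2)=-(1+t)\varphi_3(v_3)$, so $v_2\neq0$ if $t\ne-1$. From $W$ and $v_1$ we recover $t$ and $v_3$, then $v_2$, and then $\varphi_3$.
\end{proof}

\subsection{Quadratic differentials and pseudo-Anosov maps}\label{sec:quad}
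Let $q$ be a holomorphic quadratic differential on a Riemann surface $X=(S,J)$, with a set $Z$ of $4g-4$ simple zeros. Let $\pi:\Sigma\to S$ be the double cover on which $\theta=\sqrt q=dx+i\,dy$ is defined, and let $\iota$ be its involution. We denote the ramification points by $Z$ too. A form on $\Sigma$ is \emph{odd} if $\iota^*$ changes its sign.

Near $p\in Z$ there is a coordinate $w$ with $q=4w\,dw^2$. We rescale $q$ so that the discs $\{|w|\le2\}$ are embedded and disjoint, and we put $D_p=\{|w|<1\}$ and $D_p'=\{|w|<1/2\}$. Fix real closed odd forms that vanish over all $D_p$ and represent a basis of $H^1(\Sigma;\R)_\odd$. Let $\B_\R$ and $\B$ be their real and complex spans. We write $\C^Z_0$ for the vectors in $\C^Z$ with zero sum.

We say that $q$ has a \emph{Torelli symmetry} if there is a homeomorphism $\phi$ of $S$ that acts trivially on $H_1(S)$, fixes every horizontal and vertical separatrix, and lifts to $\Sigma$ with $\phi^*dx=\Lambda dx$ and $\phi^*dy=\Lambda^{-1}dy$, where $\Lambda>1$. Such a $q$ has no horizontal saddle connection. By \cite[Theorem 5.3]{McM03}, $\Lambda$ is a simple eigenvalue of $\phi^*$ on $H^1(\Sigma;\R)$, and all other eigenvalues have smaller modulus.

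\begin{lemma}\label{lm:torelli}
Differentials with a Torelli symmetry are dense among marked quadratic differentials with simple zeros.
\end{lemma}
\begin{proof}
The Torelli group is normal and contains pseudo-Anosov elements (\cite{Thu88}). The mapping class group acts minimally on the sphere $\mathcal{PMF}$ of projective measured foliations, so the fixed points of these elements are dense. If $\phi_1,\phi_2$ are two of them without common fixed points, then $\phi_1^n\phi_2^n$ is pseudo-Anosov for large $n$. By north--south dynamics, its fixed points tend to the attracting point of $\phi_1$ and the repelling point of $\phi_2$ (see \cite{MP89}). So pairs of fixed points are dense in $\mathcal{PMF}^2$. Taking horizontal and vertical foliations is a homeomorphism from the space of differentials onto the open set of filling pairs (\cite{GM91}). It remains to pass to a power that fixes all separatrices.
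\end{proof}

\section{Abelianization along a foliation}\label{sec:abel}
\noindent In this section $q$ has simple zeros and no horizontal saddle connection, and $E$ is a flat $\SL(3,\C)$-bundle over $S$ with an auxiliary Hermitian norm. We attach to $E$ a complete invariant with values in a complex torus of dimension $16g-16$.

\subsection{Dominated bundles}
Horizontal leaves in $\Sigma$ are oriented by $dx$. A point is \emph{regular} if its leaf does not meet $Z$. Let $\Pi_T$ be the parallel transport along a leaf for time $T>0$.

\begin{defi}
The bundle $E$ is \emph{dominated} along $q$ if, over the regular points of $\Sigma$, it splits into three lines $L_1\oplus L_2\oplus L_3$ that are parallel along the leaves, have angles bounded below, and satisfy $\|\Pi_T|_{L_j}\|\le Ce^{-\delta T}\|\Pi_T|_{L_{j+1}}\|$ for $j=1,2$.
\end{defi}

\noindent The splitting is unique, and $\iota$ exchanges $L_1$ and $L_3$. Put $\F^+=(L_1,L_1\oplus L_2)$ and $\F^-=(L_3,L_3\oplus L_2)$. The flag $\F^+$ is within $Ce^{-\delta T}$ of the flag of most contracted singular directions of $\Pi_T$. The latter moves by at most $Ce^{-\delta T}$ if $\Pi_T$ is followed by a bounded matrix (see \cite[Appendix A]{BPS19}). Therefore, if $x,x'$ lie on a vertical segment of length at most one and their forward rays run side by side for time $T$, then
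\begin{equation}\label{eq:holder}
\operatorname{dist}\big(\F^+(x),\F^+(x')\big)\le Ce^{-\delta T}.
\end{equation}
The same holds for $\F^-$ and backward rays. In particular these flags have one-sided limits on singular leaves. The three horizontal separatrices at $p\in Z$ define three pairwise transverse flags in $E_p$. Let $t_p$ be their triple ratio in counterclockwise order. We call $E$ \emph{generic} if $t_p\ne-1$ for all $p$.

\subsection{The invariant}\label{sec:invariant}
Let $I\subset\Sigma\setminus Z$ be a vertical segment of length at most one with regular endpoints, and trivialize $E$ over $I$ by parallel transport. Call $x\in I$ a \emph{jump} if one of its two rays hits $Z$, say at time $T_x$. There are at most $C(1+T)$ jumps with $T_x\le T$. If the forward ray hits $p$, the flags $\F^+(x_-)$, $\F^+(x_+)$ and $\F^-(x)$ are the three flags of $p$, transported to $x$. Let $U_x$ be the unipotent element that fixes the last and sends the first to the second. Define $U_x$ symmetrically at backward jumps. By \eqref{eq:holder},
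\begin{equation}\label{eq:jump}
\|U_x-1\|\le Ce^{-\delta T_x}.
\end{equation}
Hence the ordered product $U_I$ of all the $U_x$ converges absolutely, and it is uniformly bounded. It sends the pair $(\F^+,\F^-)$ at the beginning of $I$ to the pair at the end. Indeed, the partial product over $T_x\le T$ does so up to $O(Te^{-\delta T})$, by \eqref{eq:holder}.

Keep the parallel transport along horizontal segments, and replace it along $I$ by $U_I$. We call the result the \emph{abelian transport}. It preserves each $L_j$ and the volume form, and it commutes with $\iota$. It is trivial around a rectangle without zeros, because the jumps on the two vertical sides correspond. So it makes $L_1$ a local system of rank one on $\Sigma\setminus Z$.

Let $\hat S$ and $\hat\Sigma$ be the real oriented blow-ups at $Z$. For each $p$, choose a vertical separatrix in $\Sigma$ that leaves $p$ downwards. Let $\hat b_p\in\partial\hat\Sigma$ be its end and $b_p\in\partial\hat S$ the projection. Put $\hat B=\{\hat b_p\}$ and $B=\{b_p\}$. Along this separatrix, $(\F^+,\F^-)$ tends to a pair $(\F_1,\F_2)$ of flags of $p$, and the abelian transport converges. A small counterclockwise half turn in $\Sigma$ crosses three horizontal separatrices, and the contribution of all its other jumps tends to zero with its size. So its transport is the map $W$ of Lemma \ref{lm:flags}. The order $(\F_1,\F_2,\F_3)$ is clockwise, so the holonomy of $L_1$ around $p$ is $t_p^{-1}$. In particular
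\begin{equation}\label{eq:product}
\prod_{p\in Z}t_p=1 .
\end{equation}

If $E$ is generic, Lemma \ref{lm:flags} gives a vector $v_1\in L_1$ at each $\hat b_p$, up to a cube root of unity. Choose these vectors, and define
\[
\I(E)\in H^1(\hat\Sigma,\hat B;\C^*)
\]
by requiring that the transport along a path $\ell$ with ends in $\hat B$ sends $v_1$ to $\I(\ell)^{-1}v_1$.

\begin{prop}\label{prop:injective}
Let $E,E'$ be dominated and generic. If $\I(E)=\I(E')$ for some choice of the cube roots, then $E$ and $E'$ are isomorphic as flat bundles.
\end{prop}
\begin{proof}
There is an isomorphism of local systems $L_1\to L_1'$ that respects the vectors $v_1$. Using $\iota$ and then the volume forms, it extends to the other two lines. We get an isomorphism $\Theta:E\to E'$ over the regular points of $S$ which commutes with the abelian transports. At $b_p$ it conjugates $W$ to $W'$. By Lemma \ref{lm:flags} it sends the three flags of $E_p$ to those of $E'_p$. It therefore conjugates the three unipotent moves as well, and has the same limit at $p$ in all three sectors. Transporting along the separatrices, we find $\Theta(x_-)U_x=U_x'\Theta(x_-)$ at every jump. On a vertical segment, $\Theta(x)=U'_{[x_0,x]}\Theta(x_0)U_{[x_0,x]}^{-1}$ is a pure jump function of bounded variation, and all its jumps vanish. So $\Theta$ is parallel both vertically and horizontally.
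\end{proof}

\noindent The exponential map $H^1(\hat\Sigma,\hat B;\C)\to H^1(\hat\Sigma,\hat B;\C^*)$ is onto. Represent odd classes by elements of $\B$. Then
\[
H^1(\Sigma;\C)_\odd\oplus H^1(\hat S,B;\C)\longrightarrow H^1(\hat\Sigma,\hat B;\C),\qquad(\sigma,\alpha)\mapsto\sigma+\pi^*\alpha,
\]
is injective, and both sides have dimension $16g-16$. So we can write $\I(E)=\exp(\sigma+\pi^*\alpha)$. Fix loops $\ell_1,\dots,\ell_{2g}$ in $S\setminus Z$ that form a basis of $H_1(S;\Z)$, and paths $\ell_p$ from one point of $B$ to each $b_p$. The class $\alpha$ is determined by three vectors:
\begin{itemize}
\item $\res\alpha\in\C^Z_0$, its values on the loops around the zeros divided by $2\pi i$;
\item $\per\alpha\in\C^{2g}$, its values on the loops $\ell_j$;
\item $\rel\alpha\in\C^Z/\C$, its values on the paths $\ell_p$.
\end{itemize}
We have $t_p=\exp(4\pi i\res_p\alpha)$. The invariant does not change if we add to $\sigma$ an odd class with periods in $4\pi i\Z$, or to $\per\alpha$ and $\rel\alpha$ vectors with entries in $2\pi i\Z$.

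\subsection{Iteration of a Torelli symmetry}

\begin{lemma}\label{lm:iterate}
Let $\phi$ be a Torelli symmetry of $q$, and let $E$ be dominated and generic. There is $\kappa>0$ such that, with $R=\kappa\Lambda^k$, we have $\I(\phi^{k*}E)=\exp(\sigma_k+\pi^*\alpha_k)$, where
\[
\Ree\sigma_k=R[dx]+O(R^{1-\delta}),\qquad\alpha_k=O(k^2),
\]
and $c=\res\alpha_k$ is independent of $k$ and satisfies $e^{4\pi ic_p}\ne-1$.
\end{lemma}
\begin{proof}
The construction is natural, so we can take $(\sigma_k,\alpha_k)=\phi^{k*}(\sigma,\alpha)$. The space $H^1(\hat S,B;\C)$ has an invariant filtration with quotients $\C^Z/\C$, $H^1(S;\C)$ and $\C^Z_0$, and $\phi^*$ is trivial on each of them. This proves the claims about $\alpha_k$. The spectral gap recalled in Section \ref{sec:quad} gives $\Ree\sigma_k=\kappa\Lambda^k[dx]+O(\Lambda^{(1-\delta)k})$ for some real $\kappa$.

Let $\ell$ be a loop in $\Sigma$ made of a forward regular horizontal segment and a short vertical one. The horizontal part of $\phi^k\ell$ has length proportional to $\Lambda^k$, and the vertical part is short. So the holonomy of $L_1\otimes L_3^{-1}$ along $\phi^k\ell$ is $O(\exp(-\delta\Lambda^k))$. This holonomy equals $\exp(-2\sigma_k(\ell))$. Since $\int_\ell dx>0$, we get $\kappa>0$.
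\end{proof}

\section{Relative periods of harmonic forms}\label{sec:periods}
\noindent In this section we study how the relative periods of a harmonic form change when its two halves are holomorphic for different complex structures.

For small $\beta_1,\beta_2\in\B$, the closed forms $\theta+\beta_1$ and $\bar\theta+\beta_2$ define Riemann surfaces $X_1$ and $X_2$ on $S$, with opposite orientations. On $D_p$ their coordinates are $w$ and $\bar w$. For every $P\in\C^{2g}$ there are unique holomorphic $1$-forms $\omega_j$ on $X_j$ such that $\omega_1+\omega_2$ has periods $P$ on the loops $\ell_j$. Define
\[
\Phi(\beta_1,\beta_2)P=\Big(\int_{\ell_p}\omega_1+\omega_2\Big)_{p\in Z}\in\C^Z/\C .
\]
This is linear in $P$ and smooth in $(\beta_1,\beta_2)$. Write $\Phi(\beta)=\Phi(\beta,\beta)$. Note that $\Phi(0)$ is real.

\begin{prop}\label{prop:periods}
Let $g\ge3$. For $(X,q)$ in an open dense set, there is $P_0\in\R^{2g}$ such that the differential of $\beta\mapsto\Phi(\beta)P_0$ at $0$ is complex linear and maps $\B_\R$ onto $\R^Z/\R$.
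\end{prop}
\begin{proof}
\emph{Step 1: the first variation.} Let $\omega$ be holomorphic on $X$, and let $P_0$ be the periods of $\omega+\bar\omega$. Dots denote derivatives at $0$ in the direction $\beta$. The forms $\dot\omega_j$ are closed, their sum is an exact form $du$, and
\[
\dot\omega_1\wedge\theta=-\omega\wedge\beta,\qquad\dot\omega_2\wedge\bar\theta=-\bar\omega\wedge\beta .
\]
The derivative of $\Phi(\beta)P_0$ is $u|_Z$. For real $\lambda\in\C^Z_0$, let $G_\lambda$ be a real harmonic function on $X\setminus Z$ with $G_\lambda=\lambda_p\log|w|+O(1)$ near $p$. Since $\int\dot\omega_j\wedge dG_\lambda=0$, we get
\begin{align*}
2\pi\sum_p\lambda_pu(p)&=-\int_Sdu\wedge *dG_\lambda=2i\int_S\dot\omega_1\wedge\partial G_\lambda-2i\int_S\dot\omega_2\wedge\bar\partial G_\lambda\\
&=4\int_S\Ima\Big(\frac{\omega\,\partial G_\lambda}{\theta}\Big)\wedge\beta .
\end{align*}
So the differential is complex linear and real. Let $M\lambda\in H^1(\Sigma;\C)_\odd$ be the class of the odd meromorphic form $\omega\,\partial G_\lambda/\theta$, which has at most double poles at $Z$ and no residues. By Poincar\'e duality, we need $\Ima M$ to be injective on real vectors.

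It suffices that the complex linear extension of $M$ be injective. In that case some maximal minor of $M$, in real bases, is nonzero. The same minor of $\Ima(e^{is}M)$ is a trigonometric polynomial in $s$ with nonzero leading coefficient, and we replace $\omega$ by a suitable $e^{is}\omega$.

\emph{Step 2: an algebraic condition.} For $\chi\in H^0(X,K)$ put $\{q,\chi\}=2q\chi'-q'\chi\in H^0(X,K^4)$. Suppose $M\lambda=0$ for some complex $\lambda\ne0$. Then $\omega\,\partial G_\lambda/\theta$ is the differential of a nonzero odd function with at most simple poles at $Z$. Such a function has the form $\chi/\theta$ with $\chi\in H^0(X,K)$, and we get $\{q,\chi\}=2\omega\,(q\,\partial G_\lambda)$. The last factor is holomorphic. So $M$ is injective provided that
\begin{equation}\label{eq:condition}
\omega\ \text{ does not divide }\ \{q,\chi\}\ \text{ for any }\chi\neq0 .
\end{equation}
This condition is open in $(X,q,\omega)$, and it is Zariski open in $q$ for fixed $(X,\omega)$.

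\emph{Step 3: an example on every $X$.} Take $\omega$ with simple zeros, and $\psi\in H^0(X,K)$ that vanishes at none of them. The space $\omega H^0(K)+\psi H^0(K)$ has dimension at most $2g-1$, which is less than $3g-3$. Choose a quadratic differential $q_1$ outside it. Let $Q_s\chi$ be the restriction of $\{\omega\psi+sq_1,\chi\}$ to the zeros of $\omega$. Then $Q_0\chi=-\omega'\psi\chi$, so $\ker Q_0=\C\omega$. Moreover $\partial_sQ_s\omega=2\omega'q_1$ is not in the image of $Q_0$, by the choice of $q_1$. Hence $Q_s$ is injective for small $s\ne0$, which is \eqref{eq:condition}.
\end{proof}

\begin{remark}\label{rmk:two}
In genus two the hyperelliptic involution preserves $Z$ and changes the sign of every holomorphic $1$-form. This imposes a linear relation on the relative periods, and Proposition \ref{prop:periods} fails.
\end{remark}

\section{Solutions of the structure equations}\label{sec:solutions}
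\noindent In this section we fix $q$ with simple zeros and no horizontal saddle connection. We solve \eqref{eq:system} at a large scale $R$, and then we compute the invariant of the resulting flat bundles. The parameter $\beta$ lies in a small fixed ball of $\B$. All constants are independent of $R$ and $\beta$.

On $D_p$ we use the coordinate $z=R^{2/3}w$. The \emph{cores} are the discs $\{|z|\le z_0\}$, for a fixed large $z_0$. Lengths and norms refer to the metric $R^2|q|$, smoothed in the cores in a way that does not depend on $R$. Let $r$ be one plus the distance to $Z$, so that $r\le CR$, and put
\[
\|u\|_s=\sup_{x\in S}\ r(x)^s\,\|u\|_{C^{0,1/10}(B(x,1))} .
\]

\subsection{The model connection}
Give $\C^3$ the form $\langle u,u\rangle=2u_1u_3-u_2^2$, and let $H=\diag(1,0,-1)$. We parameterize isotropic lines by
\[
v_f=(f,\sqrt2,f^{-1}),\qquad f\in\C^* .
\]
The matrix $v_f^2$ has diagonal $(1,-2,1)$. The vector $m_f=Hv_f$ is orthogonal to $v_f$, it satisfies $\langle m_f,m_f\rangle=-2$, and for any $1$-form $\varsigma$
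\begin{equation}\label{eq:diagonal}
(d+\varsigma H)v_f=(d\log f+\varsigma)\,m_f .
\end{equation}
Over $S\setminus Z$, let $V$ be the quotient of $(\Sigma\setminus Z)\times\C^3$ by $\iota$, acting on the fibers by $u\mapsto(u_3,-u_2,u_1)$. This action is real, and it sends $H$ to $-H$ and $f$ to $-1/f$. Choose $\upsilon\in R\,dy+\B_\R$ with periods in $4\pi\Z$, such that $\upsilon-R\,dy$ is bounded in $\B_\R$. Then
\[
f=i\exp\Big(i\int\upsilon\Big),
\]
with the integral starting on $Z$, is a field of isotropic lines in $V$. In the next lemma, each estimate holds for all derivatives as well.

\begin{lemma}\label{lm:model}
The bundle $V$, with its form and its real structure, extends from the complement of the cores to $S$. It has orthogonal connections $A_\beta$ with $\overline{A_\beta}=A_{\bar\beta}$, and a field $f_1$ of isotropic lines, with the following properties.
\begin{enumerate}[i)]
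\item On $D_p'$ they agree with a flat model on the $z$-plane that is independent of $R$ and $\beta$. There $f_1$ is spanned by a holomorphic section $v$ with $\langle\partial_zv,\partial_zv\rangle=-2$.
\item Outside the cores, $A_\beta=d+R(dx+\beta)H+O(e^{-\delta r})$ and $f_1=fe^\nu$, with $\nu=O(r^{-1})$ and $d\nu=O(r^{-2})$. Both errors vanish outside the discs $D_p$. On $D_p'$ we have $4z\,v^2=(1+O(r^{-2}))\,v_{f_1}^2$.
\item On $D_p'$ the bundle $\mathfrak{so}(V)$ has a parallel basis whose $j$-th element is $O(e^{-\delta r})$ along the $j$-th horizontal separatrix.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varpi=e^{2\pi i/3}$ and $\mathfrak a_j(z)=\varpi^j\mathrm{Ai}(\varpi^jz)$ for $j\in\Z/3$, where $\mathrm{Ai}$ is the Airy function. These functions sum to zero, and any two of them have constant nonzero Wronskian. So $f_1=[\mathfrak a_0:\mathfrak a_1:\mathfrak a_2]$ is a local biholomorphism from $\C$ to the projective line $\{s_0+s_1+s_2=0\}$. We view this line, with its real structure, as the conic of isotropic lines of a trivial flat bundle. This is the model in i).

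On the sector $-5\pi/6<\arg(\varpi^jz)<\pi/6$, put $\zeta_j=\frac43(\varpi^jz)^{3/2}$, and lift the sector to the sheet of $\Sigma$ where $d\zeta_j=R\theta$. The classical asymptotics of $\mathrm{Ai}$ (\cite[Chapter 11]{Olv74}) give
\[
\mathfrak a_{j+1}/\mathfrak a_j=i\exp\big(\zeta_j+O(\zeta_j^{-1})\big).
\]
This holds on a larger sector, so it can be differentiated. Use the fiber coordinate $u_j=e^{-\Ree\zeta_j}s_{j+1}/s_j$. In it the flat connection is $d+R\,dx\,H$, and $f_1=fe^\nu$ with $\nu$ as stated. On the overlap of the sectors $j$ and $j+1$ we have $\zeta_{j+1}=-\zeta_j$, $\Ree\zeta_j\le-|\zeta_j|/\sqrt2$, and
\[
u_{j+1}=-1/u_j-e^{\Ree\zeta_j}.
\]
This is the gluing map of $V$, up to an exponentially small real unipotent element. A partition of unity therefore identifies the model with $V$ outside the core. We then cut off the two errors in ii) on $D_p\setminus D_p'$. The formula for $4z\,v^2$ follows from \eqref{eq:diagonal} and $d\zeta_j^2=4z\,dz^2$.

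For iii), take the nilpotent elements that fix the three points $s_{j+1}=0$. In the coordinate $u_j$ they are multiples of $e^{\Ree\zeta_j}u_j^2\partial_{u_j}$.
\end{proof}

\noindent The curvature of $A_\beta$ is $O(e^{-\delta R})$. By \eqref{eq:diagonal}, $f_1$ is positive and $\bar f_1$ is negative, uniformly in $R$. These two fields meet where $f_1$ is real, so we have to separate them. All the gluing maps above lie in $\mathrm{PSL}(2,\R)$. So the real points form an oriented circle in each conic, and it bounds two discs. Choose smoothly a center in one of the discs, and let $\mathsf g$ be the field of rotations about these centers by a nonzero angle, so small that $\mathsf g-1=O(R^{-10})$ in $C^3$. Put
\[
f_2=\mathsf g\bar f_1 .
\]
The rotation $\mathsf g$ preserves each disc and has no fixed point on the circle. Hence $f_2\ne f_1$ everywhere. No lower bound on their distance will be needed.

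\subsection{Two linear problems}
Outside the cores, write $a\in\Omega^1(\mathfrak{so}(V))$ as $a_0H+a_\perp$, with $a_0$ an odd form and $a_\perp$ off-diagonal. In the cores put $a_\perp=a$. We use the norm
\[
\|a\|_*=\|a\|_{0.8}+\|a_\perp\|_{1.8}.
\]
Since $[H,H]=0$, we have $\|[a\wedge a']\|_{1.8}\le C\|a\|_*\|a'\|_*$.

\begin{lemma}\label{lm:d}
For large $R$ there is a linear map $\mathcal G:\Omega^2(\mathfrak{so}(V))\to\Omega^1(\mathfrak{so}(V))$, continuous in $\beta$, with $d_{A_\beta}\mathcal G\Omega=\Omega$ and $\|\mathcal G\Omega\|_*\le C\|\Omega\|_{1.8}$. It gains one derivative in H\"older spaces.
\end{lemma}
\begin{proof}
Write $A=A_\beta$ and fix a large number $T$. We first build an approximate inverse $\mathcal G_1$ that preserves smoothness. Split $\Omega$ into a part supported in $\{r\le4T\}$ and a part supported in $\{r\ge3T\}$. On $\Sigma$, decompose the latter as $\Omega_0H+\Omega_+E_++\Omega_-E_-$, where $[H,E_\pm]=\pm E_\pm$.

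\emph{The component $\Omega_0$.} Use a partition of unity to split it into pieces supported in dyadic annuli about the zeros, and one piece supported where $r$ is comparable to $R$. Up to scaling these regions have finitely many shapes, and each has connected preimage in $\Sigma$. An odd $2$-form has integral zero. So each piece has an odd primitive with compact support in its region, and by scaling we lose one power of $r$. We get $a_0$ with $da_0=\Omega_0$ and $\|a_0\|_{0.8}\le C\|\Omega\|_{1.8}$, supported in $\{r\ge T\}$.

\emph{The components $\Omega_\pm$.} Write $\Omega_+=\varphi\,R^2dx\wedge dy$ and look for a primitive $u\,R\,dy$. The equation is $u'+\varsigma u=\varphi$ along the horizontal leaves, where $\varsigma=1+\beta(\partial_x)$ has real part at least $1/2$. Take
\[
u(s)=\int_0^T\chi(t/T)\exp\Big(-\int_{s-t}^s\varsigma\Big)\varphi(s-t)\,dt,
\]
where $\chi$ equals $1$ on $[0,1/2]$ and $0$ near $1$. Then $u$ is supported in $\{r\ge2T\}$, we have $\|u\|_{1.8}\le C\|\Omega\|_{1.8}$, and the equation holds with relative error $O(e^{-\delta T})$. The component $\Omega_-$ is obtained by applying $\iota$. The term $O(e^{-\delta r})$ in $A$ contributes another relative error $O(e^{-\delta T})$ in all three components.

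\emph{The part near $Z$.} Expand it in the parallel basis of Lemma \ref{lm:model} iii). The $j$-th coefficient has a primitive, bounded by $C(T)\|\Omega\|_{1.8}$, that is supported in $\{r\le5T\}$ together with a unit strip along the $j$-th separatrix. Multiply it by the $j$-th basis element and cut it off near $|w|=1/4$. The error is at most $C(T)e^{-\delta R}\|\Omega\|_{1.8}$.

Altogether $\|\mathcal G_1\Omega\|_*\le C(T)\|\Omega\|_{1.8}$, and $1-d_A\mathcal G_1$ has norm at most $Ce^{-\delta T}+C(T)e^{-\delta R}$. Next, $d_Ad_A^*$ is elliptic on $2$-forms, with bounded geometry. A parametrix of unit range gives $1=d_A\mathcal G_0+\mathcal S$, where $\mathcal G_0$ gains one derivative and $\mathcal S$ is smoothing, both with uniform bounds for $\|\cdot\|_{1.8}$. The operator $\mathcal E=(1-d_A\mathcal G_1)\mathcal S$ is smoothing, and its norm is less than $1/2$ if first $T$ and then $R$ are large. Take $\mathcal G=(\mathcal G_0+\mathcal G_1\mathcal S)(1-\mathcal E)^{-1}$.
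\end{proof}

\noindent Let $X_1$ and $X_2$ be the Riemann surfaces defined by $R(dx+\beta)+i\upsilon$ and $R(dx+\beta)-i\upsilon$. These are the surfaces of Section \ref{sec:periods}, with $\beta_j=\beta+O(R^{-1})$. Let $\n_1$ be a section of $N_{f_1}$ that equals $4z\,v^2$ on $D_p'$ and $v_f^2$ outside the discs $D_p$, interpolated by a cut-off function. Put $\n_2=\mathsf g\bar\n_1\mathsf g^{-1}$. Outside the cores, both sections are bounded and have diagonal $(1,-2,1)+O(r^{-2})$. If $\eta$ is a meromorphic $1$-form on $X_j$ with at most simple poles on $Z$, then $\eta\,\n_j$ is smooth.

\begin{lemma}\label{lm:dbar}
Let $\eta$ be such a form, let $R$ be large and let $\|a\|_*$ be small. There is $\Psi_j(a)\in\Omega^1(N_{f_j})$ with $d_{A_\beta+a}\Psi_j(a)=0$ and
\[
\|\Psi_j(a)-\eta\,\n_j\|_{1.5}\le C\big(\|a\|_*+R^{-0.2}\big)\|\eta\,\n_j\|_{0.9}.
\]
It depends continuously on the data, and
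\[
\|\Psi_j(a)-\Psi_j(a')\|_{1.5}\le C\|a-a'\|_*\|\eta\,\n_j\|_{0.9}.
\]
\end{lemma}
\begin{proof}
We treat $j=1$. The case $j=2$ reduces to it after the gauge change $\mathsf g$, which adds $O(R^{-10})$ to $a$, and complex conjugation.

\emph{Step 1: the equation.} Let $\mathcal D$ be the connection on $N_{f_1}$ with $\mathcal D\n_1=b_0\n_1$, where $b_0$ is $dz/z$ times a cut-off function supported in the cores. It is smooth, and $\mathcal D(\eta\,\n_1)=0$. We claim that \eqref{eq:codazzi} for $A_\beta+a$ can be written as
\begin{equation}\label{eq:beltrami}
\mathcal D\Psi=-b\wedge\Psi,\qquad\Psi^{0,1}=\mu\,\Psi^{1,0},
\end{equation}
where types refer to $X_1$, and $b$ and $\mu$ are Lipschitz functions of $a$ with
\[
\|b\|_{1.8}+\|\mu\|_{0.8}\le C(\|a\|_*+R^{-0.2}).
\]
Outside the cores, take $m=m_{f_1}$ in \eqref{eq:codazzi}. Suppose first that $a=0$. Outside the discs $D_p$, formula \eqref{eq:diagonal} gives $b=\mu=0$. On $D_p\setminus D_p'$ both are $O(R^{-2})$. On $D_p'$ we have $\mu=0$, and the connection in \eqref{eq:codazzi} differs from $\mathcal D$ by a $(1,0)$-form $h_0\varepsilon$ with $h_0=O(r^{-2})$. For general $a$, the form $\varepsilon$ changes by $O(|a|)$. The form $\vartheta$ changes only by $O(|a_\perp|)$, because $Hv_{f_1}=m_{f_1}$. Since $\varepsilon\wedge\Psi=0$, we may subtract $h_0$ times the new $\varepsilon$ from the connection. This proves the claim.

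\emph{Step 2: the linear estimate.} Given $G\in\Omega^2(N_{f_1})$ and $M\in\Omega^{0,1}(N_{f_1})$, we construct $\Psi'=\mathcal K(G,M)$, linear in $(G,M)$, with
\[
\mathcal D\Psi'=G,\qquad\Psi'^{\,0,1}=M,\qquad\|\Psi'\|_{1.5}\le C(\|G\|_{2.6}+\|M\|_{1.6}).
\]
Write $M=m'\n_1$, $G=(g'+b_0\wedge m')\n_1$ and $\Psi'=(u+m')\n_1$. We must solve $\bar\partial u=g'-\partial m'$ on $X_1\setminus Z$ for a $(1,0)$-form $u$.

Here we work in the unscaled surface. Let $\mathcal C_s$ be the space of $C^{0,1/10}$ forms on $X_1\setminus Z$ whose coefficients in $w$ are $O(|w|^{-s})$, in the scale-invariant H\"older norm on dyadic annuli. Passing from H\"older norms at scale $1$ to H\"older norms at scale $r$ costs a factor $r^{0.1}$. Flat distance to $Z$ is proportional to $R|w|^{3/2}$, so
\[
\|g'\|_{\mathcal C_{11/4}}+\|m'\|_{\mathcal C_{7/4}}\le CR^{-1/2}(\|G\|_{2.6}+\|M\|_{1.6}).
\]
Near $p$ the equation reads
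\[
\bar\partial(wu)=wg'+dw\wedge m'-\partial(wm').
\]
On a disc, the Cauchy transform is bounded from $\mathcal C_{7/4}$ to $\mathcal C_{3/4}$, and the Beurling transform is bounded on $\mathcal C_{3/4}$. This gives local solutions in $\mathcal C_{7/4}$. After cutting them off, we are left with data supported away from $Z$. For these there is a solution with at most simple poles on $Z$, because $H^1(X_1,K(Z))=0$. So $u\in\mathcal C_{7/4}$, with the same bound as the data. The surfaces $X_1$ stay in a compact smooth family, so the construction can be made uniform and continuous in $\beta$.

Scaling back gives the estimate for $\Psi'$ outside the cores. In a core, $\Psi'^{\,1,0}=O(|z|^{-3/4})$ solves $\bar\partial\Psi'^{\,1,0}=G-\mathcal DM$ on the punctured disc. The singularity is removable, and the Schauder estimate completes the bound.

\emph{Step 3.} To solve \eqref{eq:beltrami} we solve
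\[
\Psi=\eta\,\n_1+\mathcal K\big(-b\wedge\Psi,\ \mu\Psi^{1,0}\big).
\]
We have $\|b\wedge\Psi\|_{2.7}+\|\mu\Psi\|_{1.7}\le C(\|a\|_*+R^{-0.2})\|\Psi\|_{0.9}$. So the Neumann series converges and gives all the statements.
\end{proof}

\subsection{The nonlinear problem}
Fix $c\in\C^Z_0$ with $e^{4\pi ic_p}\ne-1$ for all $p$. From now on constants may depend on $c$. Besides $\beta$, our parameters are $P\in\C^{2g}$ and $c_1,c_2\in\C^Z_0$, subject to
\begin{equation}\label{eq:range}
|P|\le(\log R)^4,\qquad|c_1-c|\le(\log R)^{-1/2},\qquad|c_2|\le(\log R)^{-1/2}.
\end{equation}
There are unique meromorphic forms $\eta_j$ on $X_j$, with at most simple poles on $Z$ and residues $c_j$, such that $\eta=\eta_1+\eta_2$ has periods $P$. Near $p$,
\[
\eta=c_1(p)\frac{dw}w+c_2(p)\frac{d\bar w}{\bar w}+\text{a smooth form}.
\]
Outside the cores, $|\eta_j|\le C|c_j|r^{-1}+C(\log R)^4R^{-2/3}r^{-1/3}$. Since $r\le CR$, it follows that
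\begin{equation}\label{eq:small}
\|\eta_j\n_j\|_{0.9}\le C|c_j|+C(\log R)^4R^{-0.1}.
\end{equation}
This is bounded for $j=1$, and tends to zero for $j=2$.

\begin{prop}\label{prop:solve}
For large $R$ there are smooth forms $a,\Psi_1,\Psi_2$, continuous in $(\beta,P,c_1,c_2)$, such that $A=A_\beta+a$, $f_j$ and $\Psi_j$ satisfy the hypotheses of Proposition \ref{prop:frame}. The norms $\|a\|_*$ and $\|\Psi_j-\eta_j\n_j\|_{1.5}$ tend to zero as $R\to\infty$, uniformly in the parameters.
\end{prop}
\begin{proof}
Let $\Psi_j(a)$ be given by Lemma \ref{lm:dbar}. Their bracket takes values in $\mathfrak{so}(V)$, because both are symmetric. So \eqref{eq:system} holds at a fixed point of
\[
a\longmapsto-\mathcal G\Big(F_{A_\beta}+\tfrac12[a\wedge a]+[\Psi_1(a)\wedge\Psi_2(a)]\Big).
\]
Put $\epsilon=\|\eta_2\n_2\|_{0.9}+R^{-1}$, which tends to zero. By \eqref{eq:small} and Lemma \ref{lm:dbar}, the last bracket has size $O(\epsilon)$ and Lipschitz constant $O(\epsilon)$ for the norm $\|\cdot\|_{1.8}$. By Lemma \ref{lm:d}, the map is a contraction of a ball of radius $C\epsilon$ for $\|\cdot\|_*$. The fixed point depends continuously on the parameters. It is small, so $f_1$ remains positive and $f_2$ negative.

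If $a$ is of class $C^{k,1/10}$, so are the $\Psi_j$, by elliptic regularity for \eqref{eq:beltrami}. Then $a$ is of class $C^{k+1,1/10}$, by Lemma \ref{lm:d}. Hence the solution is smooth.
\end{proof}

\subsection{The holonomy of the solutions}
Let $\nabla=A+\Psi_1+\Psi_2$. Outside the cores we have
\begin{equation}\label{eq:normal}
\nabla=d+\big(R(dx+\beta)+a_0\big)H+\eta\,\diag(1,-2,1)+\mathcal R .
\end{equation}
Here $a_0=O(r^{-0.8})$ is odd and $\eta=O(r^{-0.9})$ is even. The diagonal entries of $\mathcal R$ are $O(r^{-1.5})$, and its other entries are $O(r^{-0.9})$.

\begin{prop}\label{prop:holonomy}
For large $R$, the bundle $(V,\nabla)$ is dominated along $q$ and generic. Its invariant is $\exp(\sigma+\pi^*\alpha)$, where $\sigma$ and $\alpha$ are continuous in the parameters and
\begin{align*}
\sigma&=R[dx+\beta]+O(R^{1/5}),&\res\alpha&=c_1-c_2+O(R^{-1/2}),\\
\per\alpha&=P+O(R^{-1/2}),&\rel\alpha&=\Phi(\beta)P-\tfrac23(\log R)(c_1+c_2)+O(1).
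\end{align*}
The implied constants are uniform in the range \eqref{eq:range}.
\end{prop}
\begin{proof}
\emph{Step 1: domination.} Fix a large $r_1$. A regular leaf that passes within $r_1$ of a zero runs through a flat half-plane at that zero. We push it into this half-plane by a detour of slope $\pm1$ contained in $\{r\le4r_1\}$. The new path stays in $\{r\ge r_1\}$, and $x$ increases along it. By \eqref{eq:normal}, parallel transport along this path is a small perturbation of the equation $u'=-Hu$. The roughness of exponential dichotomies (\cite[Lecture 4]{Cop78}) gives a dominated splitting. Since $\nabla$ is flat and the detours are bounded, this is a dominated splitting along the leaf. Its constants, and hence those of \eqref{eq:holder} and \eqref{eq:jump}, are uniform in the scaled metric. By variation of constants, on $\{r\ge4r_1\}$ the line $L_1$ is spanned by a vector
\[
\mathbf v=\big(1,\ O(r^{-0.9}),\ O(r^{-0.9})\big).
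\]

\emph{Step 2: the abelian transport.} Let $I$ be a horizontal or vertical segment of length at most one in this region. Its jumps have $T_x\ge r-2$, so their total size is $O(e^{-\delta r})$. Take the first component of the transport equation. The off-diagonal entries of $\nabla$ enter it only through their products with the small entries of $\mathbf v$. So the abelian transport along $I$ multiplies $\mathbf v$ by $e^{-\mathcal L(I)}$, where
\begin{equation}\label{eq:log}
\mathcal L(I)=\int_I\big(R(dx+\beta)+a_0+\eta\big)+O(r^{-1.5}).
\end{equation}
The logarithm $\mathcal L$ is additive. It vanishes on small rectangles, where it is small and lies in $2\pi i\Z$. So it defines a class in $H^1(\hat\Sigma;\C)$. This class is continuous in the parameters, because the flags are continuous in them and the sum of the jumps converges uniformly.

Represent cycles by horizontal and vertical segments of total length $O(R)$, at distance comparable to $R$ from $Z$. On such a cycle the errors in \eqref{eq:log} add up to $O(R^{-1/2})$, and $\int a_0=O(R^{1/5})$. On odd cycles $\eta$ cancels. On even cycles the odd forms cancel. This gives the formulas for $\sigma$, $\res\alpha$ and $\per\alpha$. In particular $t_p\to e^{4\pi ic_p}\neq-1$, so the bundle is generic.

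\emph{Step 3: the vectors $v_1$.} On each bounded part of the $z$-plane at $p$, the connection $\nabla$ converges to the model connection plus $4c_p\,v^2dz$, uniformly in the parameters. By uniform domination, the three flags at $p$ are determined up to $Ce^{-\delta T}$ by the restriction of $\nabla$ to $\{r\le T\}$. So they converge too. The limit flags are pairwise transverse with triple ratio $e^{4\pi ic_p}$. Hence we can choose $v_1$ continuously, so that it converges to a nonzero vector.

Transport $v_1$ along the vertical separatrix to a regular point where $r$ is close to $4r_1$. The jumps on this segment have $T_x\ge\delta R$, so they are negligible. The result is a multiple of $\mathbf v$ by a factor that has a bounded continuous logarithm. With these logarithms, $\mathcal L$ becomes a class $\sigma+\pi^*\alpha\in H^1(\hat\Sigma,\hat B;\C)$ whose exponential is $\I$.

\emph{Step 4: relative periods.} Let $\ell_p$ approach its two ends along the vertical separatrices, and stay at distance comparable to $R$ from $Z$ otherwise. Complete its two lifts by half turns at bounded distance from $Z$, so that their ends lie in $\hat B$. The sum of the values of $\mathcal L$ on them is $2\alpha(\ell_p)+O(1)$. In \eqref{eq:log} the odd forms cancel between the two lifts, and $r^{-1.5}$ is integrable. So $\alpha(\ell_p)$ is, up to $O(1)$, the integral of $\eta$ over $\ell_p$ truncated at $|w|\asymp R^{-2/3}$.

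The form $\eta$ is the sum of a regular form with periods $P$ and a singular form with periods zero. The first contributes $\Phi(\beta)P+o(1)$, since $|P|\le(\log R)^4$ and $\beta_j=\beta+O(R^{-1})$. The second contributes $(c_1+c_2)\log|w|$ at the two ends, up to $O(1)$. This is the last formula.
\end{proof}

\section{Prescribing the holonomy}\label{sec:main}
\noindent In this section $g\ge3$. We first choose a foliation adapted to an admissible representation, and then we prove the three theorems.

\subsection{The choice of the foliation}

\begin{lemma}\label{lm:choice}
Let $\rho$ be admissible. After precomposing $\rho$ with a mapping class, its flat bundle $E$ is dominated and generic along a differential $q$ that has a Torelli symmetry and satisfies the conclusion of Proposition \ref{prop:periods}.
\end{lemma}
\begin{proof}
Let $\Gamma\subset S$ be the trivalent graph dual to the given triangulation. Its complement is an annulus with core $\gamma$. Each puncture is joined to itself by an edge, so we can give lengths to the edges of $\Gamma$ for which the two sides of the annulus are equally long. Gluing in a flat cylinder produces a differential $q_0$ with simple zeros, whose vertical saddle connections form $\Gamma$. For $q$ in a small neighborhood $\mathcal U$ of $q_0$, the graph $\Gamma$ still consists of saddle connections transverse to the horizontal direction. Each horizontal leaf then alternately crosses an edge of $\Gamma$ and the annulus, with bounded twisting.

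Let $\mathsf T$ be the Dehn twist about $\gamma$ whose positive powers make arcs entering the annulus, from either side, turn along the boundary orientation. The parallel transport of $\mathsf T^{N*}E$ along a leaf is a product
\[
\cdots M_2\,\rho(\gamma)^{\pm N}M_1\,\rho(\gamma)^{\pm N}\cdots,
\]
where the $M_j$ belong to a finite set that is independent of $N$ and of $q\in\mathcal U$. Each $M_j$ corresponds to an edge of the triangulation. The flags at the two ends of this edge are transverse. This says that $M_j$ sends the attracting flag of the factor on its right to a flag transverse to the repelling flag of the factor on its left.

For large $N$ the ping-pong argument applies: each block $M_j\rho(\gamma)^{\pm N}$ sends the flags uniformly transverse to its repelling flag, with strong contraction, to flags uniformly transverse to the repelling flag of the next block. So $\mathsf T^{N*}E$ is dominated along all $q\in\mathcal U$ without horizontal saddle connections. Moreover the flag of a ray tends, as $N\to\infty$, to the repelling flag of the first factor that the ray meets. Thus the three flags at a zero tend to the three flags of the dual triangle, uniformly on $\mathcal U$. Fix $N$ so large that they are in general position. Finally, choose $q\in\mathcal U$ by Proposition \ref{prop:periods} and Lemma \ref{lm:torelli}.
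\end{proof}

\subsection{Admissible representations}\label{sec:proofC}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The statement is invariant under the mapping class group, so we may assume the conclusion of Lemma \ref{lm:choice}. Let $\phi$ be the Torelli symmetry, and let $R=\kappa\Lambda^k$, $\sigma_k$, $\alpha_k$ and $c$ be as in Lemma \ref{lm:iterate}. For each large $k$ we find parameters for which $\nabla$ has the same invariant as $\phi^{k*}E$.

\emph{Step 1: the choice of logarithms.} Let $P_0$ be given by Proposition \ref{prop:periods}. Since $\per\alpha_k=O(k^2)$, we can choose
\[
P^*\in\per\alpha_k+2\pi i\Z^{2g}\qquad\text{with}\qquad P^*=ik^3P_0+O(k^2).
\]
Consider the maps
\[
\B_\R\longrightarrow\R^Z/\R,\qquad\beta'\longmapsto k^{-3}\Ree\big(\Phi(i\beta')P^*\big).
\]
Near $0$ they converge in $C^1$ to $\beta'\mapsto\Ree\big(i\Phi(i\beta')P_0\big)$. The limit vanishes at $0$, because $\Phi(0)$ is real. By complex linearity its differential at $0$ is minus that of $\beta'\mapsto\Phi(\beta')P_0$, which is onto. The vector $\rel\alpha_k+\frac23(\log R)c$ is $O(k^2)$. So, by the implicit function theorem, there is $\beta'=o(1)$ with
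\[
\Ree\big(\Phi(i\beta')P^*\big)=\Ree\big(\rel\alpha_k+\tfrac23(\log R)\,c\big).
\]

Add to $\sigma_k$ an odd class with periods in $4\pi i\Z$, to get a class $\sigma^*$ with $\Ima\sigma^*=R[\beta']+O(1)$. Define $\beta^*$ by $\sigma^*=R[dx+\beta^*]$. By Lemma \ref{lm:iterate}, $\beta^*=i\beta'+O(R^{-\delta})$, so $\Phi(\beta^*)P^*=\Phi(i\beta')P^*+o(1)$. The real parts now agree, and we can add to $\rel\alpha_k$ a vector with entries in $2\pi i\Z$ to get
\[
\varrho^*=\Phi(\beta^*)P^*-\tfrac23(\log R)\,c+O(1).
\]
The data $(\sigma^*,c,P^*,\varrho^*)$ are another logarithm of $\I(\phi^{k*}E)$.

\emph{Step 2: the exact solution.} Write $\beta=\beta^*+\beta''$, $P=P^*+P'$ and $c_1=c+c_2+c'$. For a constant $M$ to be chosen, consider the product of balls
\[
|\beta''|\le R^{-1/2},\qquad|P'|\le1,\qquad|c'|\le\frac1{\log R},\qquad|c_2|\le\frac M{\log R}.
\]
It lies in the range \eqref{eq:range} for large $k$. On this set, Proposition \ref{prop:holonomy} gives
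\begin{align*}
R^{-1}(\sigma-\sigma^*)&=[\beta'']+O(R^{-4/5}),&\res\alpha-c&=c'+O(R^{-1/2}),\\
\per\alpha-P^*&=P'+O(R^{-1/2}),&-\frac{3(\rel\alpha-\varrho^*)}{4\log R}&=c_2+O\Big(\frac1{\log R}\Big),
\end{align*}
where we identify $\C^Z/\C$ with $\C^Z_0$. The implied constants do not depend on $M$. Choose $M$ larger than the last one. For large $k$, the identity minus the left-hand sides is a continuous map of the product of balls to itself. At a Brouwer fixed point all four left-hand sides vanish.

\emph{Step 3.} By Proposition \ref{prop:injective}, the corresponding bundle $(V,\nabla)$ is isomorphic to $\phi^{k*}E$. Proposition \ref{prop:frame} gives a positive complex Lagrangian minimal surface with this holonomy. Reparameterizing it by a diffeomorphism isotopic to $\phi^{-k}$, we obtain a surface with holonomy $\rho$. Before the reparameterization, $J_1$ is uniformly quasiconformal to $X$. Afterwards it is at bounded Teichm\"uller distance from $\phi^k(X)$, which leaves every compact set as $k\to\infty$.
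\end{proof}

\subsection{Anosov representations}\label{sec:proofA}
A Borel Anosov representation $\rho$ has a continuous equivariant boundary map $\xi$ from $\partial\pi_1(S)$ to the space of flags, which depends continuously on $\rho$ and sends distinct points to transverse flags. For $\gamma\neq1$, the matrix $\rho(\gamma)$ is loxodromic with attracting flag $\xi(\gamma^+)$ (\cite{Lab06},\cite{GW12}). We call $\rho$ \emph{degenerate} if the points of all the flags of $\xi$ lie on one line, or if all their lines pass through one point. A degenerate representation is reducible.

\begin{lemma}\label{lm:anosov}
A non-degenerate Borel Anosov representation is admissible.
\end{lemma}
\begin{proof}
Suppose that $\rho$ is not admissible, and let $\gamma$ be any non-separating simple closed curve. We first show that $\rho$ or its dual preserves, on $\pi_1(S\setminus\gamma)$, a line that contains a limit point of this subgroup.

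The surface $S\setminus\gamma$ is obtained by gluing opposite sides of an ideal $(4g-2)$-gon, whose vertices alternate between the two punctures. Triangulate the polygon so that each puncture is joined to itself by a diagonal. If we remove a triangle, each remaining piece of the polygon is glued to the largest piece. So the dual graph is $2$-connected. By an ear decomposition, its fundamental group at any vertex is generated by simple cycles through that vertex. No simple cycle is peripheral, since each peripheral loop runs twice along some edge.

Cut $S$ along $\gamma$, and put a base point with its flag on each boundary curve. The mapping class group of the cut surface acts algebraically on the representations of its fundamental groupoid. A finite index subgroup $\mathcal M$ preserves each component of the Zariski closure of the orbit of $\rho$, and then the closure of $\mathcal M\rho$ is irreducible. At each point of this orbit, some triangle has collinear points or concurrent lines. These are finitely many Zariski closed conditions, so one of them holds on all of $\mathcal M\rho$. Up to duality, the three points of one triangle $\Delta$ are always collinear. Let $l$ be the line that they span for $\rho$.

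A simple cycle $\gamma'$ through $\Delta$ cuts off one corner. Twisting $n$ times about $\gamma'$ moves the point of that corner by $\rho(\gamma')^{\pm n}$, and it fixes the other two points. For $n$ in a nonzero subgroup of $\Z$, the moved point lies on $l$. As $n\to\pm\infty$ it tends to the attracting and the repelling point of $\rho(\gamma')$, because $\gamma'$ is not peripheral. So $l$ joins these two points, and $\rho(\gamma')$ preserves $l$. Such cycles generate $\pi_1(S\setminus\gamma)$. Thus $l$ is invariant under this group and contains all its limit points.

Since $g\ge3$, there are three disjoint curves with connected complement. Two of them, $\gamma_1$ and $\gamma_2$, give a line for the same one of $\rho$ and its dual. Both lines contain the limit points of $\pi_1(S\setminus(\gamma_1\cup\gamma_2))$, so they coincide. The groups $\pi_1(S\setminus\gamma_1)$ and $\pi_1(S\setminus\gamma_2)$ generate $\pi_1(S)$. So this line is invariant and contains the whole limit set, which means that $\rho$ is degenerate.
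\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lm:anosov} and Theorem \ref{thm:C}, it remains to show that a quasi-Hitchin representation $\rho$ is not degenerate. Join it to a Fuchsian representation by a path of Borel Anosov representations. The triple ratio of $\xi$ is a continuous $\C^*$-valued function on the connected space of counterclockwise triples in $\partial\pi_1(S)$. At the Fuchsian end it is identically $1$. So it has a logarithm, continuous along the path, which starts at $0$.

Fix $q$ with simple zeros and no horizontal saddle connection. Its leaves are uniform quasi-geodesics, so every Borel Anosov representation is dominated along $q$. The flags at a zero are the values of $\xi$ at the ends of its three separatrices. By \eqref{eq:product}, the sum of the logarithms over these $4g-4$ triples lies in $2\pi i\Z$. By continuity it is zero. If $\rho$ were degenerate, its triple ratio would be identically $-1$. The logarithm would then be a constant odd multiple of $\pi i$, and the sum could not vanish.
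\end{proof}

\subsection{Generic representations}\label{sec:proofB}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The variety $\Hom(\pi_1(S),\SL(3,\C))$ is irreducible (\cite{RBC96}), and irreducible representations are smooth points of it (\cite{Gol84}). Take standard generators $a_j,b_j$, with $a_1$ represented by $\gamma$, and triangulate $S\setminus\gamma$ as in the proof of Lemma \ref{lm:anosov}. The irreducible representations for which $\rho(\gamma)$ has distinct eigenvalues form a connected, Zariski open complex manifold $\mathcal X$. Let $\mathcal X'\to\mathcal X$ be the six-sheeted cover given by an ordering of the eigenvalues.

This cover is connected. Indeed, fix a pair of matrices $M,N$ that acts irreducibly. Send $(a_2,b_2,a_3,b_3)$ to $(M,N,N,M)$, send $a_1$ to any matrix with distinct eigenvalues, and send the other generators to the identity. Moving $\rho(a_1)$ along loops realizes every permutation of its eigenvalues.

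On $\mathcal X'$ the flags of all the triangles are holomorphic functions. At a Fuchsian representation, with the eigenvalues ordered by modulus, they are in general position. So general position fails only on a proper analytic subset of $\mathcal X'$, whose image in $\mathcal X$ is closed and has measure zero. The set where $\rho(\gamma)$ is not loxodromic is also closed and has measure zero. Outside these two sets $\rho$ is admissible, and Theorem \ref{thm:C} applies.
\end{proof}

\end{document}
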